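\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=25mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\renewcommand{\arraystretch}{1.3}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\vac}{\mathbf 1}
\newcommand{\g}{\mathfrak g}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\tA}{\widetilde A}
\newcommand{\tC}{\widetilde C}
\newcommand{\tR}{\widetilde R}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Mat}{Mat}

\title[Chiral algebras of superconformal QCD]
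{Generators and Branching Rules for the Chiral Algebras of Superconformal QCD}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Beem, Lemos, Liendo, Peelaers, Rastelli and van Rees defined the chiral algebra of $SU(N)$ gauge theory with $2N$ flavors as a BRST cohomology, and conjectured that the flavor currents and the baryons generate it. We prove the conjecture for every $N$. More precisely, we decompose the cohomology into simple modules over the affine algebra of $\mathfrak{gl}_{2N}$ at level $-N$, and the decomposition is multiplicity free. We also solve the same problem for $SO(N)$ with $N-2$ flavors. There the cohomology is nonzero in every ghost number and is governed by a dual pair formed by $SL_2$ and $L_{-N/2}(\mathfrak{sp}_{2N-4})$.

The proof embeds the cohomology in the tensor product of an algebra of chiral differential operators and a small free field algebra. A Casimir gap then matches the affine highest-weight vectors with Virasoro primary vectors of central charge $1$ or $-2$.
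\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and the conjecture}

The construction of \cite{BLLPRvR} attaches a vertex algebra to a four-dimensional $\mathcal N=2$ superconformal field theory. For a gauge theory with complexified gauge group $G$ and matter $T^*R$, the definition is purely algebraic. One takes the $\beta\gamma$ system $S$ on the $G$-module $R$ and forms the relative semi-infinite cohomology
\[
 A=H^{\frac\infty2+\bullet}(\widehat\g,\g;S).
\]
The Euler characteristic of $A$ is the Schur index, an explicit matrix integral. It does not determine the generators of $A$, or even the dimensions of its weight spaces.

The basic examples are the superconformal QCD theories, in which $G$ is classical and $R$ is built from its defining representation. For $G=SL_N$ there are $2N$ flavors. The quadratic invariants of $G$ give currents of $\mathfrak{sl}_{2N}$ at level $-N$ and a Heisenberg current. The $N\times N$ minors of the quark and antiquark fields give two multiplets of conformal weight $N/2$, called baryons. Conjecture~2 of \cite[Section~5.2.3]{BLLPRvR} states that, for $N>2$, the $W$-algebra generated by these fields is all of $A$. The companion conjecture for $N=2$, that $A\cong L_{-2}(\mathfrak{so}_8)$, was proved by Arakawa \cite{ArakawaS}.

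Several results bear on this problem. Beem and Garner \cite{BG} show that the cohomology of every superconformal gauge theory is graded unitary, hence simple, and carries an action of $USp(2)$. Linshaw and Song \cite{LS} find strong generators of the commutant $S^{\g[t]}$ for special linear and symplectic groups. This commutant maps to $A$, but surjectivity is a separate question. Arakawa and Moreau \cite[Section~8]{AM} show that the highest weight of a simple ordinary $L_{-N}(\mathfrak{sl}_{2N})$-module is a multiple of the middle fundamental weight. Vanishing and embedding theorems for quiver vertex algebras are proved in \cite{CSYZ}, and He \cite{He} proves the parallel generation conjecture for $\mathcal N=4$ Yang--Mills theory with gauge group $SU(N)$.

The closest work is that of Arakawa, Dai and Song \cite{ADS} on BRST reductions with boundary fermions. Under their hypotheses they prove BRST vanishing and simplicity. For symplectic and orthogonal groups they identify the reduction, or a $\Z_2$-orbifold of it, with a simple affine vertex superalgebra. For special linear groups they show that it is a conformal extension of an affine vertex superalgebra.

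\subsection{Main result}

Write $L_k(\lambda)$ for the simple affine module of level $k$ and highest weight $\lambda$, and $\pi_m$ for the Fock module of baryon number $m$. Put
\[
 I=\{(t,m)\in\Z^2:\ t\ge|m|,\ t\equiv m\ (\mathrm{mod}\ 2)\}.
\]

\begin{theorem}[The chiral algebras of superconformal QCD]\label{thm:main}
\leavevmode
\begin{enumerate}
\item Let $G=SL_N$, $N\ge2$, with $2N$ flavors, and let $\varpi$ be the $N$th fundamental weight of $\mathfrak{sl}_{2N}$. Then $A$ is concentrated in ghost number zero and is strongly generated by the $\mathfrak{gl}_{2N}$ currents and the baryons. As a module over the currents,
\[
 A\cong\bigoplus_{(t,m)\in I}L_{-N}(t\varpi)\otimes\pi_m .
\]
The summand $(t,m)$ has lowest conformal weight $tN/2+(t^2-m^2)/4$.

\item Let $G=SO_N$, $N\ge3$, with $N-2$ flavors, and let $\varpi$ be the last fundamental weight of $\mathfrak{sp}_{2N-4}$. Then $A$ is strongly generated by the $\mathfrak{sp}_{2N-4}$ currents and two odd baryon multiplets, of highest weight $\varpi$, conformal weight $N/2$ and ghost numbers $\pm1$. The group $SL_2$ acts on $A$ by automorphisms, its weights are the ghost numbers, and
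\[
 A\cong\bigoplus_{t\ge0}S^t(\C^2)\otimes L_{-N/2}(t\varpi).
\]
The summand $t$ has lowest conformal weight $tN/2+t(t-1)/2$.
\end{enumerate}
In both cases $A$ is simple, its conformal vector is the Sugawara vector, and the singular operator products of two baryons involve only the currents. In particular, Conjecture~2 of \cite{BLLPRvR} holds.
\end{theorem}

To our knowledge, the branching rules and the resulting generation statements are new for $SL_N$ with $N\ge3$ and for $SO_N$ with $N\ge4$. The case $SO_3$ is $\mathcal N=4$ Yang--Mills theory, whose chiral algebra is the small $\mathcal N=4$ algebra of central charge $-9$; see \cite{He,AdamovicN4,CGL}. Simplicity is due to \cite{BG}, and we include a short proof.

We have not determined how far the results of \cite{ADS} extend to the case without boundary fermions. We therefore claim no priority for the vanishing and Sugawara statements in part~(1), or for the symplectic case treated in Section~\ref{sec:sp}. Part~(2) lies outside the range of any vanishing theorem, since every ghost number occurs.

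\subsection{Strategy of proof}

The argument has three steps.

\smallskip\noindent\emph{Localization.}
We invert the determinant of a matrix of mesons and adjoin its square root $\delta$. The BRST cohomology then becomes a tensor product $\cD\otimes\cF$. Here $\cD$ is an algebra of chiral differential operators, and $\cF$ is a half-lattice algebra or a pair of symplectic fermions. Since $A$ is simple, it embeds in this product. Realizations of this shape were proposed in \cite{BMR}, and for $\mathfrak{sl}_2$ they are the inverse Hamiltonian reductions of \cite{AdamovicInv}.

\smallskip\noindent\emph{A Casimir gap.}
Apart from the baryon current, the currents involve $\cF$ only through one Virasoro vector. The Virasoro decomposition of $\cF$ therefore splits $\cD\otimes\cF$ into affine submodules. We shift $L_0$ by a coweight, show that highest-weight vectors lie in the ground space of each summand, and use a Casimir inequality to leave a single line. The combination of a shifted Hamiltonian with a Casimir gap is used by Jin \cite{Jin} to prove the simplicity of quotients of minimal $W$-algebras.

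\smallskip\noindent\emph{Return to the cohomology.}
The projections to the summands show that no singular vector of $A$ is a descendant. Self-duality then makes $A$ semisimple over the currents. Finally, the subalgebra generated by currents and baryons projects nontrivially to every summand.

\subsection{Organization of the paper}

Section~\ref{sec:common} reduces Theorem~\ref{thm:main} to two conditions. These are checked for $SL_N$ in Section~\ref{sec:sl} and for $SO_N$ in Section~\ref{sec:so}. Section~\ref{sec:sp} applies the same framework to symplectic gauge groups. Appendix~\ref{app:data} contains the numerical data.

\section{Common framework}\label{sec:common}

We work over $\C$, and vertex algebras may have odd elements. Modes are defined by $Y(a,z)=\sum_r a_{(r)}z^{-r-1}$. Long roots of the flavor algebra have squared length $2$. The arc space of an affine variety $Z$ is denoted by $J_\infty Z$.

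\subsection{Free fields, currents, and depth}

We treat the following three families together, with $\Omega$ the symplectic form on $\C^{2N}$:
\[
\begin{array}{c|c|c|c|c|c}
G&n&R&E&\ff&k\\ \hline
SL_N&N&\{(X,Y)\in\Mat_{N\times n}\times\Mat_{n\times N}\}&YX&\mathfrak{sl}_{2n}&-N\\
SO_N&N-2&\{X\in\Mat_{N\times n}\}&X^{\mathsf T}X&\mathfrak{sp}_{2n}&-N/2\\
Sp_{2N}&2N+2&\{X\in\Mat_{2N\times n}\}&X^{\mathsf T}\Omega X&\mathfrak{so}_{2n}&-2N
\end{array}
\]
The group acts by $X\mapsto gX$ and $Y\mapsto Yg^{-1}$, so $E$ is an invariant $n\times n$ matrix.

Let $S$ be the $\beta\gamma$ system in which the $\gamma$ are the linear coordinates on $R$. All its generators have conformal weight $1/2$. Let $b_\alpha,c^\alpha$ be ghosts of conformal weights $1,0$ and ghost numbers $-1,1$, indexed by an orthonormal basis of $\g$. The trace form of $R$ is the Killing form, so the usual BRST operator $Q$ squares to zero. It commutes with the modes of the total conformal vector $T$ and of the total gauge currents $Qb_\alpha$. Let $\Lambda'$ be the subalgebra generated by the $b_\alpha$ and $\partial c^\alpha$. As in \cite{BLLPRvR}, the relative complex and the chiral algebra are
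\[
 C=(S\otimes\Lambda')^G,\qquad A=H(C,Q).
\]
The conformal weight spaces $A_h$ are finite-dimensional, they vanish for $h<0$, and $A_0=\C\vac$.

The $G$-invariant quadratic elements of $S$ are primary cocycles. They give currents of $\ff$ at level $k$. For $G=SL_N$ there is one further current $j$, commuting with $\ff$, which we normalize by
\[
 j_{(0)}X=X/N,\qquad j_{(0)}Y=-Y/N,\qquad j_{(1)}j=-2.
\]
From now on, \emph{the currents} means those of $\ff$, together with $j$ when it is present.

Sorting quadratic terms into the types $\beta\beta$, $\beta\gamma$ and $\gamma\gamma$ gives
\[
 \ff=\fn_-\oplus\fl\oplus\fn_+ .
\]
The entries of $E$ span $\fn_+$. The Levi factor $\fl$ is $\mathfrak s(\mathfrak{gl}_n\oplus\mathfrak{gl}_n)$ in the first family and $\mathfrak{gl}_n$ in the others. We choose a Borel subalgebra of $\fl$ and add $\fn_+$ to obtain one of $\ff$.

Let $x\in\fl$ act by $1/2$ on every $\gamma$ and by $-1/2$ on every $\beta$. The \emph{depth} is the eigenvalue of $L_0-x_{(0)}$. Thus $\gamma$ and $c$ have depth $0$, the fields $\beta$ and $b$ have depth $1$, and $\partial$ raises depth by one. The operator $Q$ preserves depth. The $r$th mode of a current in $\fn_+$, $\fl$ or $\fn_-$ lowers depth by $r+1$, $r$ or $r-1$, respectively.

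\subsection{Self-duality}

For a module $M$ over the currents, let $\Sing M$ be the common kernel of their positive modes. Let $M^-$ be the sum of the images of their negative modes.

\begin{lemma}\label{lem:dual}
The vertex algebra $A$ is simple, and $\dim(\Sing A)_h=\dim(A/A^-)_h$ for every $h$.
\end{lemma}

\begin{proof}
For $a,a'\in S\otimes\Lambda'$ of conformal weight $h$, set
\begin{equation}\label{eq:form}
 \langle a,a'\rangle\vac=\sum_{i\ge0}\frac1{i!}\,(L_1^ia)_{(2h-i-1)}a' .
\end{equation}
Up to a phase depending on $h$, this is the standard invariant form \cite{Li} of the free field algebra $S\otimes\Lambda'$. It is nondegenerate and $G$-invariant, so it is nondegenerate on $C_h$. For a current $J$, the adjoint of $J_{(r)}$ is $\pm J_{(-r)}$.

The operator $Q$ is a derivation commuting with $L_1$. Applying it to \eqref{eq:form} gives $\langle Qa,a'\rangle=\pm\langle a,Qa'\rangle$. Since $C_h$ is finite-dimensional, the form descends to a nondegenerate form on $A_h$. By \eqref{eq:form}, every nonzero ideal of $A$ then contains $\vac$. Moreover, $\Sing A$ is the orthogonal complement of $A^-$.
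\end{proof}

\subsection{Localization and the residual algebra}

We define an \'etale $G$-map $\tR\to R$ and a $G$-invariant map $\tR\to Z$.

For $G=SL_N$ or $SO_N$, obtain $\tR$ from $R$ by adjoining an invertible, $G$-invariant function $\delta$ with $\delta^2=\det E$. Let
\[
 Z_0=\{(E,\delta):\delta^2=\det E\ne0\},
\]
where $E$ is arbitrary for $SL_N$ and symmetric for $SO_N$. For $SO_N$ put $Z=Z_0$. For $SL_N$ put $Z=Z_0\times\C^\times$, with last coordinate $\varphi=\delta^{-1}\det X$.

For $G=Sp_{2N}$, write $X=(X',X'')$ with $X'$ square, and let $\tR=\{\det X'\ne0\}$. Let $Z=Z_0$ be the variety of pairs $(X'^{\mathsf T}\Omega X',\,X'^{\mathsf T}\Omega X'')$. Such a pair consists of a nondegenerate skew matrix and an arbitrary $2N\times2$ matrix.

The following properties hold in all three cases.
\begin{enumerate}
\item[(G1)] \'Etale locally on $Z$ one has $\tR\cong G/H\times Z$, where $H=SO_2$ for $G=SO_N$ and $H=1$ otherwise.
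\item[(G2)] Suitable entries $z_1,\dots,z_d$ of $E$ are \'etale coordinates on the connected variety $Z_0$.
\item[(G3)] The vector fields of $\fl$ descend to $Z_0$ and span each of its tangent spaces. For $SL_N$ they annihilate $\varphi$, and $j$ acts on $Z$ as $\varphi\,\partial/\partial\varphi$.
\end{enumerate}
The last two are immediate from the matrix descriptions. For (G1), the map $\tR\to Z$ is a principal $G$-bundle unless $G=SO_N$. In that case its fibers are single orbits by Witt's theorem. Matrices $X$ whose last two rows vanish have stabilizer $SO_2$, and they provide \'etale local sections, because $GL_n\to Z_0$ is smooth and surjective.

The $\beta\gamma$ system extends along \'etale maps \cite{MSV,GMS}. Explicitly, there is a vertex algebra $\widetilde S\supset S$ generated by the commuting functions $\cO(\tR)$ and the fields $\beta$. The zero modes of the $\beta$ act on functions as partial derivatives, and $\widetilde S\cong\cO(J_\infty\tR)\otimes\C[\partial^r\beta]$ as a vector space. Put
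\[
 \tC=(\widetilde S\otimes\Lambda')^G,\qquad \tA=H(\tC,Q).
\]
Both are graded by depth, with all functions in depth zero.

Filter $\tC$ by \emph{order}, the number of factors $\partial^r\beta$ and $\partial^rb$. This filtration is finite in each depth and is preserved by $Q$. Its associated graded is the classical complex
\begin{equation}\label{eq:classical}
 \gr\tC=\Bigl(\cO(J_\infty T^*\tR)\otimes{\textstyle\bigwedge}[\partial^rb,\partial^{r+1}c:r\ge0]\Bigr)^G .
\end{equation}
The differential here is the Koszul differential of the moment map plus the Chevalley--Eilenberg differential of the positive loop algebra of $\g$.

For $G=SO_N$, identify $\g$ with $\bigwedge^2\C^N$ with its standard form. Let $X_1,\dots,X_n$ be the columns of $X$, and use the Hodge star to define
\[
 \xi=\delta^{-1}*(X_1\wedge\dots\wedge X_n):\tR\to\g,\qquad
 \chi^-=\sum_\alpha\xi^\alpha b_\alpha,\qquad
 \chi^+=\sum_\alpha\xi^\alpha\partial c^\alpha .
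\]
The map $\xi$ is $G$-equivariant and $\fl$-invariant, and $(\xi|\xi)=1$. Its value at a point spans the Lie algebra of the stabilizer of that point.

\begin{lemma}\label{lem:chi}
The elements $\chi^\pm\in\tC$ are cocycles.
\end{lemma}

\begin{proof}
Their symbols are cocycles in \eqref{eq:classical}; for $\chi^-$ this holds because the moment map vanishes on stabilizers. Since $\chi^+$ has order zero, it follows that $Q\chi^+=0$.

Similarly, $Q\chi^-$ has order zero, depth one and ghost number zero, so it is a one-form on $\tR$. Let $J$ be a total gauge current or a current in $\fl$. Then $J_{(1)}\chi^-$ has depth zero and ghost number $-1$, so it vanishes. Hence $J_{(1)}Q\chi^-=0$. On one-forms, $J_{(1)}$ is contraction with the vector field of $J$. These vector fields span the tangent spaces of $\tR$ by (G1) and (G3), so $Q\chi^-=0$.
\end{proof}

We now define a subalgebra $\cF\subset\tA$, called the \emph{residual algebra}, with a conformal vector $T_\cF$. For $Sp_{2N}$ we take $\cF=\C$. In the other two cases we also define a Virasoro vector $\tau\in\cF$, a grading called \emph{charge}, and two baryons $B^\pm\in A$.

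\smallskip\noindent\emph{The case $SL_N$.}
Let $\cF$ be generated by $\varphi^{\pm1}$ and $j$. The charge is the eigenvalue of $j_{(0)}$. Put $u=j+2\varphi^{-1}\partial\varphi$. From $j_{(1)}(\varphi^{-1}\partial\varphi)=1$ we obtain
\[
 u_{(1)}j=0,\qquad u_{(1)}u=2,\qquad u_{(0)}\varphi^m=j_{(0)}\varphi^m=m\varphi^m .
\]
Thus the part of $\cF$ of charge $m$ is the irreducible Fock module for $u$ and $j$ generated by $\varphi^m$. A nonzero ideal contains some invertible element $\varphi^m$, so $\cF$ is simple. Set
\[
 \tau=\tfrac14{:}uu{:},\qquad T_\cF=\tau-\tfrac14{:}jj{:},\qquad
 B^+=\delta\varphi=\det X,\qquad B^-=\delta\varphi^{-1}=\det Y .
\]

\smallskip\noindent\emph{The case $SO_N$.}
Let $\cF$ be generated by $\chi^\pm$. The charge is the ghost number. Since $(\xi|\xi)=1$ and $(\partial\xi|\xi)=0$, we have $\chi^-(z)\chi^+(w)\sim(z-w)^{-2}$, and each $\chi^\pm$ has regular product with itself. Hence $\cF$ is the simple algebra of one pair of symplectic fermions. Let $\tau=T_\cF$ be its conformal vector, and set $B^\pm=\delta\chi^\pm$. These are polynomial in $X$, so they are cocycles in $C$.

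\smallskip
In both cases $B^\pm$ has charge $\pm1$ and conformal weight $N/2$. The \emph{baryons} are the elements of $U(\ff)B^\pm$.

Let $\operatorname{Vir}(\mathsf c,h)$ be the simple Virasoro module of central charge $\mathsf c$ and lowest weight $h$. We use the known decompositions of rank-one Fock modules \cite{KR,DG} and of symplectic fermions \cite{Kausch}. They state that $\cF=\bigoplus_{(t,m)\in I}\cF_{t,m}$, where $\cF_{t,m}$ has charge $m$ and, as a module over $\tau$ and $j$,
\begin{equation}\label{eq:vir}
 \cF_{t,m}\cong
 \begin{cases}
 \operatorname{Vir}(1,h_t)\otimes\pi_m,\quad h_t=t^2/4,&G=SL_N,\\
 \operatorname{Vir}(-2,h_t),\quad h_t=t(t+1)/2,&G=SO_N.
 \end{cases}
\end{equation}
Let $w_{t,m}$ be the lowest vector of $\cF_{t,m}$. In the second case, the $w_{t,m}$ with $t$ fixed span a copy of $S^t(\C^2)$ under the group $SL_2$ rotating $\chi^\pm$.

\subsection{The localized cohomology}

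Let $\cD\subset\tA$ be generated by $\cO(Z_0)$ and the currents of $\fl$. Let $\Xi$ be the exterior algebra on the $\partial^r\chi^\pm$ if $G=SO_N$, and let $\Xi=\C$ otherwise.

\begin{proposition}[Free field realization]\label{prop:loc}
There are isomorphisms
\[
 \gr\tA\cong\cO(J_\infty T^*Z)\otimes\Xi,\qquad \tA\cong\cD\otimes\cF .
\]
The depth-zero part of $\cD$ is $\cO(Z_0)$, and $T=T_\cD+T_\cF$ with $T_\cD\in\cD$. The natural map $A\to\tA$ is injective.
\end{proposition}

\begin{proof}
\emph{Step 1: the classical complex of a product.}
Suppose that $\tR=G/H\times Z$. Then \eqref{eq:classical} is $\cO(J_\infty T^*Z)\otimes K$, where $K$ is the classical complex of $G/H$. Choose an $H$-stable decomposition $\g=\mathfrak h\oplus\mathfrak m$. Restriction to the fiber over the base point identifies $K$ with the $H$-invariants of the free supercommutative algebra on
\[
 \partial^{r+1}y,\qquad\partial^r\eta,\qquad\partial^rb,\qquad\partial^{r+1}c\qquad(r\ge0).
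\]
Here the $y$ are formal exponential coordinates on $G/H$, and the $\eta$ are the $\mathfrak m$-components of the moment map. All these generators have positive depth, so $K$ is finite-dimensional in each depth.

Up to signs, the linear part of the differential is
\[
 \partial^{r+1}y\mapsto\partial^{r+1}c_{\mathfrak m},\qquad
 \partial^rb_{\mathfrak m}\mapsto\partial^r\eta,
\]
and it kills the other generators. Its cohomology is $\Xi_0=\bigwedge[\partial^rb_{\mathfrak h},\partial^{r+1}c_{\mathfrak h}]$, on which $H$ acts trivially. Filtering by polynomial degree gives $\dim H(K)\le\dim\Xi_0$ in each depth.

Now set all jets of $y,\eta,b_{\mathfrak m},c_{\mathfrak m}$ equal to zero. Since $\mathfrak h$ is abelian and fixes the base point, this defines a chain map from $K$ to $\Xi_0$ with zero differential. It sends the cocycles $\partial^r\chi^\pm$ to the generators of $\Xi_0$. Hence $\Xi$ injects into $H(K)$, and the dimension bound gives $H(K)=\Xi$.

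\emph{Step 2: gluing.}
The differential of \eqref{eq:classical} is $\cO(Z)$-linear, and the complex commutes with \'etale base change on $Z$. The isomorphism of Step~1 does not depend on the trivialization. Indeed, it respects $\partial$, fixes $\cO(Z)$ and $\chi^\pm$, and identifies a class of depth one, order one and ghost number zero with the vector field by which that class acts on $\cO(Z)$. By (G1),
\[
 H(\gr\tC)\cong\cO(J_\infty T^*Z)\otimes\Xi .
\]

\emph{Step 3: lifting.}
By (G3), this differential algebra is generated by the symbols of $\cO(Z)$, of the currents of $\fl$, and of $j$ or $\chi^\pm$ when present. All of these elements are $Q$-cocycles, the last by Lemma~\ref{lem:chi}. Taking normally ordered products lifts every classical class to a cocycle. The spectral sequence of the order filtration therefore degenerates. This gives the formula for $\gr\tA$ and shows that $\cD$ and $\cF$ generate $\tA$.

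\emph{Step 4: factorization.}
The algebras $\cD$ and $\cF$ commute, by (G3) and the $\fl$-invariance of $\xi$. So multiplication maps $\cD\otimes\cF$ onto $\tA$. Since $\cF$ is an irreducible module over itself with only scalar endomorphisms, the kernel has the form $\cD'\otimes\cF$. The map is injective on $\cD$, so $\cD'=0$.

The depth-zero part of $\tA$ is $\cO(Z)$, so that of $\cD$ is $\cO(Z_0)$. The generators of $\cF$ have the same operator products with $T$ as with $T_\cF$. Hence $T-T_\cF$ lies in the commutant of $\cF$, which is $\cD$. Finally, $A\to\tA$ preserves the vacuum, so it is injective by Lemma~\ref{lem:dual}.
\end{proof}

We regard $A$ as a subalgebra of $\cD\otimes\cF$. On $\cF$ the depth equals the conformal weight.

\subsection{Parabolic invariants and the conformal vector}

\begin{lemma}\label{lem:inv}
Suppose that $v\in\tA$ is killed by $J_{(r)}$ for all $J\in\fn_+$, $r\ge0$, and for all $J\in\fl$, $r\ge1$. Then $v\in\cO(Z_0)\otimes\cF$.
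\end{lemma}

\begin{proof}
Let $\zeta_i$ be the symbol of $\partial/\partial z_i$, with $z_i$ as in (G2). For $r\ge0$, the mode $z_{i(r)}$ lowers order by one. On $\gr\tA$ it induces a nonzero multiple of the derivative with respect to $\partial^r\zeta_i$. So the symbol of $v$ contains none of these variables. It is therefore the symbol of an element of $\cO(J_\infty Z_0)\otimes\cF$, and that element is also killed by the $z_{i(r)}$. Subtracting it and inducting on order gives $v\in\cO(J_\infty Z_0)\otimes\cF$.

Suppose that some $\partial^rz_i$ with $r\ge1$ occurs in $v$, and take $r$ maximal. For $J\in\fl$,
\[
 0=J_{(r)}v=r!\sum_iJ(z_i)\,\frac{\partial v}{\partial(\partial^rz_i)} .
\]
By (G3) all these partial derivatives vanish, a contradiction.
\end{proof}

\begin{corollary}\label{cor:sug}
The conformal vector $T$ of $A$ is the Sugawara vector of the currents.
\end{corollary}

\begin{proof}
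Let $T'$ be their difference. The currents are primary of weight one for both vectors, so $T'$ commutes with the currents and is a Virasoro vector. Its central charge is zero by Appendix~\ref{app:data}. Thus $L_1T'=L_2T'=0$.

Lemma~\ref{lem:inv} and $\fl$-invariance give $T'\in1\otimes\cF$. For $Sp_{2N}$ this forces $T'=0$. In the other cases $T'$ commutes with $j$, when present, and is $\tau$-primary of weight $2$. No $h_t$ in \eqref{eq:vir} equals $2$, so again $T'=0$.
\end{proof}

By a \emph{highest-weight vector} we mean a nonzero $\ff$-weight vector killed by all positive modes of the currents and by the zero modes of the positive root vectors. For a weight $\lambda$ of $\ff$, put
\begin{equation}\label{eq:Phi}
 \Phi(\lambda)=\frac{(\lambda|\lambda+2\rho)}{2(k+h^\vee)}-\lambda(x),
\end{equation}
where $\rho$ and $h^\vee$ refer to $\ff$. By Corollary~\ref{cor:sug}, a highest-weight vector of weight $\lambda$ in $\tA$ has depth $\Phi(\lambda)$ if $G\ne SL_N$. If $G=SL_N$ and the vector has charge $m$, its depth is $\Phi(\lambda)-m^2/4$.

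\subsection{A branching criterion}

In this subsection $G$ is $SL_N$ or $SO_N$. The function $\delta$ spans a one-dimensional $\fl$-module of weight $\varpi$. We use the classical decomposition of the polynomial ring $\C[E]$ on square or symmetric matrices \cite[Sections~5.6--5.7]{GW}. It shows that $\cO(Z_0)$ is a multiplicity-free sum of finite-dimensional $\fl$-modules, with highest vectors
\[
 p_\nu\delta^s,\qquad s\in\Z,\qquad \nu=(\nu_1\ge\dots\ge\nu_n=0).
\]
Here $p_\nu$ is the product over $i<n$ of the $i\times i$ corner minor of $E$ raised to the power $\nu_i-\nu_{i+1}$. Let $\lambda_{\nu,s}$ be the weight of $p_\nu\delta^s$. It is dominant for $\ff$ exactly when $s\ge0$, and $\lambda_{0,s}=s\varpi$; see Appendix~\ref{app:data}.

The two conditions to be checked in each type are the following.
\begin{enumerate}
\item[(H1)] The currents of $\fn_-$ lie in $\cD\otimes1+\cD\otimes\tau$.
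\item[(H2)] For $s\ge0$ one has $\Phi(\lambda_{\nu,s})\ge h_s$, with equality exactly when $\nu=0$.
\end{enumerate}
The currents of $\fl\oplus\fn_+$ lie in $\cD$. So under (H1), every summand of
\[
 \tA=\bigoplus_{(t,m)\in I}\tA_{t,m},\qquad\tA_{t,m}=\cD\otimes\cF_{t,m},
\]
is stable under the currents. The projections $\pr_{t,m}$ then commute with the currents, with $\cD$ and with $L_0$.

\begin{proposition}[The extremal line]\label{prop:line}
Assume \textup{(H1)} and \textup{(H2)}. Every highest-weight vector of dominant weight in $\tA_{t,m}$ is a multiple of $\delta^t\otimes w_{t,m}$.
\end{proposition}

\begin{proof}
Let $v$ be such a vector, and write $w=w_{t,m}$. Lemma~\ref{lem:inv} gives $v\in\cO(Z_0)\otimes\cF_{t,m}$. By Corollary~\ref{cor:sug}, $L_rv=0$ for $r>0$. The corresponding modes of $T_\cD$ kill $\cO(Z_0)$, since they lower depth. When $j$ is present, its positive modes kill $v$ as well. Hence $v$ is $\tau$-primary and lies in $\cO(Z_0)\otimes w$. After rescaling,
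\[
 v=p_\nu\delta^s\otimes w,\qquad s\ge0 .
\]

We claim that $v_0=\delta^s\otimes w$ is also a highest-weight vector. The space $\cO(Z_0)\otimes w$ is the part of $\tA_{t,m}$ of least depth, so only the modes $F_{(1)}$ with $F\in\fn_-$ need attention. They preserve depth, and we may write
\[
 F_{(1)}v_0=\theta(F)\,v_0,\qquad\theta:\fn_-\to\cO(Z_0).
\]
The map $\theta$ is $\fl$-equivariant, because $\C v_0$ is $\fl$-stable. The entries of $E^{-1}$ span a copy of the irreducible module $\fn_+^*\cong\fn_-$. By multiplicity freeness, the image of $\theta$ is either zero or this span.

For $e\in\fn_+$, the mode $e_{(-1)}$ acts on $\cO(Z_0)\otimes w$ by multiplication. The commutator
\[
 [F_{(1)},e_{(-1)}]=[F,e]_{(0)}+k(F|e)
\]
preserves $\C[E]v_0$. Moving $F_{(1)}$ past the factors of $p_\nu$ therefore gives
\[
 0=F_{(1)}v\in p_\nu\theta(F)v_0+\C[E]v_0 .
\]
If $\theta\ne0$, it follows that $p_\nu E^{-1}$ has polynomial entries. This is impossible, since the irreducible polynomial $\det E$ divides neither $p_\nu$ nor a nonzero cofactor. So $\theta=0$, which proves the claim.

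Both $v$ and $v_0$ have the depth of $w$. This depth is $h_t$ for $SO_N$ and $h_t-m^2/4$ for $SL_N$. Comparing with the statement after \eqref{eq:Phi}, we obtain
\[
 \Phi(\lambda_{\nu,s})=h_t=\Phi(\lambda_{0,s}).
\]
By (H2), $\nu=0$ and $h_s=h_t$. Since $s,t\ge0$, we conclude that $s=t$.
\end{proof}

\begin{theorem}[Branching criterion]\label{thm:criterion}
Assume \textup{(H1)} and \textup{(H2)}, and put $A_{t,m}=\pr_{t,m}(A)$.
\begin{enumerate}
\item One has $A=\bigoplus_{(t,m)\in I}A_{t,m}$. Each $A_{t,m}$ is a simple module over the currents, with highest-weight vector $\delta^t\otimes w_{t,m}$.
\item The singular operator products of two baryons lie in the current algebra $A_{0,0}$.
\item The currents and the baryons strongly generate $A$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $A'\subset A$ be the vertex subalgebra generated by the currents and $B^\pm$.

\emph{Step 1: every projection of $A'$ is nonzero.}
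The fields $\delta^{\pm1}$ commute with $B^\pm$, and with $j$ when it is present. The algebra generated by all these fields is therefore contained in the $\cD$-submodule generated by $A'$. That algebra contains $\cF$. Thus $A'$ generates $\tA$ as a $\cD$-module. Since $\pr_{t,m}$ is $\cD$-linear and nonzero, $\pr_{t,m}(A')\ne0$.

\emph{Step 2: singular vectors are not descendants.}
The nonzero module $A_{t,m}$ is a graded quotient of $A$. Each nonzero conformal weight space of $\Sing A_{t,m}$ is thus a finite-dimensional $\ff$-module, and contains a highest-weight vector of dominant weight. The lowest weight space of $A_{t,m}$ is one such space. By Proposition~\ref{prop:line} it is the only one, and it is irreducible with highest vector $\delta^t\otimes w_{t,m}$. In particular $\Sing A_{t,m}\cap A_{t,m}^-=0$. Applying all the projections gives
\begin{equation}\label{eq:disjoint}
 \Sing A\cap A^-=0 .
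\end{equation}

\emph{Step 3: semisimplicity.}
Lemma~\ref{lem:dual} and \eqref{eq:disjoint} give $A=\Sing A\oplus A^-$. By induction on conformal weight, $\Sing A$ generates $A$ over the currents. Let $U\subset(\Sing A)_h$ be irreducible under the zero modes. A proper submodule of the module generated by $U$ is graded, by Corollary~\ref{cor:sug}, and lies in weights greater than $h$. It therefore lies in $A^-$. If it were nonzero, its lowest vectors would contradict \eqref{eq:disjoint}. So $U$ generates a simple module, and $A$ is semisimple.

Consequently $A_{t,m}$ is semisimple, and by Step~2 it is simple. For fixed $m$, these modules are pairwise nonisomorphic. The part of $A'$ of charge $m$ is a submodule of $\bigoplus_tA_{t,m}$ with all projections nonzero, so it is the whole sum. Hence
\[
 A'=A=\bigoplus_{(t,m)\in I}A_{t,m},
\]
which proves (1).

\emph{Step 4: closure and strong generation.}
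Since $\delta$ has conformal weight $n/2$, the lowest conformal weight of $A_{t,m}$ is
\begin{equation}\label{eq:weights}
 \frac{tN}2+\frac{t^2-m^2}4\quad(G=SL_N),\qquad
 \frac{tN}2+\frac{t(t-1)}2\quad(G=SO_N).
\end{equation}
The baryons form the lowest spaces of $A_{1,\pm1}$, so the positive modes of the currents kill them. For baryons $B,B'$ and $r\ge0$, the vector $B_{(r)}B'$ has even charge and conformal weight at most $N-1$. By \eqref{eq:weights} it lies in $A_{0,0}$. This proves (2).

Call the currents and the baryons generators. Let $U_p$ be the span of all vectors $a^1_{(r_1)}\cdots a^l_{(r_l)}\vac$, where $r_i\in\Z$ and the $a^i$ are generators whose weights add up to at most $p$. These spaces exhaust $A'=A$. For generators $a,a'$ and $r\ge0$, we have shown that $a_{(r)}a'$ is a normally ordered polynomial in generators and their derivatives. Its weight is at most $\operatorname{wt}a+\operatorname{wt}a'-1$. By the commutator formula, the modes in a spanning vector of $U_p$ supercommute modulo $U_{p-1}$. Any mode with $r_i\ge0$ can thus be moved to the right, where it kills the vacuum. Induction on $p$ proves (3).
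\end{proof}

\section{Type $SL_N$}\label{sec:sl}

\subsection{The lowering currents and the Casimir gap}

\begin{proposition}\label{prop:sl}
Conditions \textup{(H1)} and \textup{(H2)} hold for $G=SL_N$.
\end{proposition}

\begin{proof}
A current $F\in\fn_-$ has depth $2$ and commutes with $j$. The commutant of $j$ in $\cF$ is the Heisenberg algebra generated by $u$. Hence
\[
 F=F_0\otimes1+F_1\otimes u+F_2\otimes\tau+F_3\otimes\partial u,
\]
where $F_0,F_1,F_2,F_3\in\cD$ have depths $2,1,0,0$.

By the affine relations, $J_{(r)}F\in\cD\otimes1$ for $J\in\fn_+$ and $r\ge0$, while $J_{(r)}F=0$ for $J\in\fl$ and $r\ge1$. These modes act on the factor $\cD$ alone, so they all kill $F_1$. Lemma~\ref{lem:inv} puts $F_1$ in depth zero, and therefore $F_1=0$. The coefficient of $u$ in $L_1F=0$ is now $2F_3$. Thus $F_3=0$, and (H1) holds.

For (H2), put $\sigma(\nu)=\sum_{i<i'\le n}(\nu_i-\nu_{i'})\ge0$. Appendix~\ref{app:data} gives
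\[
 \Phi(\lambda_{\nu,s})=\frac{s^2}4+\frac1n\Bigl(\sum_i\nu_i(\nu_i+s)+\sigma(\nu)\Bigr).
\]
For $s\ge0$, the bracket is positive unless $\nu=0$.
\end{proof}

\subsection{Generators and characters}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $SL_N$]
Both $\cD$ and $\cF$ lie in ghost number zero, and hence so does $A$. By Proposition~\ref{prop:sl}, Theorem~\ref{thm:criterion} applies. The simple module $A_{t,m}$ has highest weight $t\varpi$ and charge $m$, so it is $L_{-N}(t\varpi)\otimes\pi_m$. The remaining assertions are Theorem~\ref{thm:criterion}(2) and (3), formula \eqref{eq:weights}, Lemma~\ref{lem:dual} and Corollary~\ref{cor:sug}.
\end{proof}

The branching rule can be inverted to recover the affine characters from the Schur index. For $y$ in a maximal torus of $SL_{2N}$, let $\mathcal I_m$ be the supertrace of $q^{L_0}y$ on the part of $C$ of charge $m$.

\begin{corollary}
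For every $t\ge0$,
\[
 \operatorname{tr}_{L_{-N}(t\varpi)}q^{L_0}y
 =\prod_{r\ge1}(1-q^r)\,\Bigl(q^{t^2/4}\,\mathcal I_t-q^{(t+2)^2/4}\,\mathcal I_{t+2}\Bigr),
\]
where $L_0$ on the left is the Sugawara operator of $\mathfrak{sl}_{2N}$.
\end{corollary}

\begin{proof}
By the Euler--Poincar\'e principle, $\mathcal I_m$ is the character of the part of $A$ of charge $m$. The character of $\pi_m$ is $q^{-m^2/4}\prod_{r\ge1}(1-q^r)^{-1}$. Divide by it, and subtract the branching rules for $m=t$ and $m=t+2$.
\end{proof}

\section{Type $SO_N$}\label{sec:so}

\subsection{The lowering currents and the Casimir gap}

\begin{proposition}\label{prop:so}
Conditions \textup{(H1)} and \textup{(H2)} hold for $G=SO_N$.
\end{proposition}

\begin{proof}
A current in $\fn_-$ has depth $2$ and ghost number zero, and $\cD$ lies in ghost number zero. The part of $\cF$ of ghost number zero and weight at most $2$ is spanned by $\vac$ and ${:}\chi^-\chi^+{:}$. The latter is a multiple of $\tau$, so (H1) holds.

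With $\sigma$ as above, Appendix~\ref{app:data} gives
\[
 \Phi(\lambda_{\nu,s})=\frac{s(s+1)}2+\frac1n\Bigl(\sum_i\nu_i(2\nu_i+2s+1)+\sigma(\nu)\Bigr).
\]
For $s\ge0$, the bracket is positive unless $\nu=0$.
\end{proof}

\subsection{Generators and the dual pair}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $SO_N$]
By Proposition~\ref{prop:so}, Theorem~\ref{thm:criterion} applies. It gives one copy of $L_{-N/2}(t\varpi)$ in each of the ghost numbers $-t,-t+2,\dots,t$.

Let $SL_2$ act on $\cD\otimes\cF$ by rotating $\chi^\pm$. It fixes $\cD$ and $\tau$, so by (H1) it fixes the currents. It also rotates $B^\pm$. It therefore preserves $A$, which these fields generate. For fixed $t$, the highest-weight vectors $\delta^t\otimes w_{t,m}$ span a copy of $S^t(\C^2)$. This gives the stated decomposition. The remaining assertions follow as for $SL_N$.
\end{proof}

In particular, $A^{SL_2}=L_{-N/2}(\mathfrak{sp}_{2N-4})$. The cohomology in ghost number zero is strictly larger, being the sum of the modules $L_{-N/2}(t\varpi)$ over all even $t$.

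\section{An application to symplectic gauge groups}\label{sec:sp}

For the third family the residual algebra is trivial, and the Casimir gap alone determines the cohomology. The statement is the purely bosonic form of the symplectic identification in \cite{ADS}. We include it to complete the list of classical groups.

\begin{theorem}
For $G=Sp_{2N}$, $N\ge1$, with $2N+2$ flavors, one has $A\cong L_{-2N}(\mathfrak{so}_{4N+4})$.
\end{theorem}

\begin{proof}
Let $v\in A$ be a highest-weight vector of weight $\lambda$. By Lemma~\ref{lem:inv} it has depth zero, so it is represented by an element of $\cO(R)^G$. By the Cauchy formula, $\lambda$ is a partition with at most $2N=n-2$ parts. Appendix~\ref{app:data} gives
\[
 0=\Phi(\lambda)=\frac1{2n}\Bigl(\sum_i\lambda_i(\lambda_i+1)+\sum_{i<i'\le n-2}(\lambda_i-\lambda_{i'})\Bigr).
\]
Hence $\lambda=0$, and $v$ has conformal weight zero. Thus $\Sing A=\C\vac$. By Lemma~\ref{lem:dual}, $A=\C\vac\oplus A^-$, so the currents generate $A$. Since $A$ is simple, it is the simple affine vertex algebra.
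\end{proof}

\appendix
\section{Central charges and Casimir data}\label{app:data}

The central charge of $T$ is $-\dim R-2\dim\g$. The Sugawara central charge is $k\dim\ff/(k+h^\vee)$, increased by $1$ when $j$ is present. Both equal the last entry of the following table.
\[
\begin{array}{c|c|c|c|c|c}
G&\dim R&\dim\g&\dim\ff&k+h^\vee&\text{central charge}\\ \hline
SL_N&2N^2&N^2-1&4n^2-1&n&2-4N^2\\
SO_N&Nn&N(N-1)/2&n(2n+1)&n/2&-N(2N-3)\\
Sp_{2N}&2Nn&N(2N+1)&n(2n-1)&n&-2N(4N+3)
\end{array}
\]

We write weights in the standard coordinates $\varepsilon_i$. The expressions for $\Phi$ in the text follow from those below and the identity
\[
 \sum_{i\le l}a_i(l+1-2i)=\sum_{i<i'\le l}(a_i-a_{i'}).
\]

For $\ff=\mathfrak{sl}_{2n}$ one has $\lambda_{\nu,s}=(\mu_1,\dots,\mu_n,-\mu_n,\dots,-\mu_1)$ with $\mu_i=\nu_i+s/2$. Here $2\rho_i=2n+1-2i$ and $\lambda_{\nu,s}(x)=\sum_i\mu_i$. Therefore
\[
 \Phi(\lambda_{\nu,s})=\frac1n\sum_{i=1}^n\mu_i(\mu_i+n+1-2i).
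\]

For $\ff=\mathfrak{sp}_{2n}$ the coordinates of $\lambda_{\nu,s}$ are $\lambda_i=2\nu_i+s$. Here $(\varepsilon_i|\varepsilon_i)=1/2$, $\rho_i=n+1-i$ and $\lambda(x)=\frac12\sum_i\lambda_i$. Therefore
\[
 \Phi(\lambda)=\frac1{2n}\sum_{i=1}^n\lambda_i(\lambda_i+n+2-2i).
\]

For $\ff=\mathfrak{so}_{2n}$ one has $(\varepsilon_i|\varepsilon_i)=1$, $\rho_i=n-i$ and $\lambda(x)=\frac12\sum_i\lambda_i$. Therefore
\[
 \Phi(\lambda)=\frac1{2n}\sum_{i=1}^n\lambda_i(\lambda_i+n-2i).
\]

\end{document}
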